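\documentclass[10pt]{article}
\usepackage{typearea}\typearea{14}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\qedm}{\rule{1.5mm}{3mm}}
\newcommand{\pf}{\noindent{\em Proof:} }
\newcommand{\ex}[1]{\langle#1\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\hc}{\hat{c}}
\newcommand{\hcd}{\hat{c}^\dagger}
\newcommand{\hn}{\hat{n}}
\newcommand{\hm}{\hat{m}}
\newcommand{\hp}{\hat{p}}
\newcommand{\hq}{\hat{q}}
\newcommand{\hA}{\hat{A}}
\newcommand{\hB}{\hat{B}}
\newcommand{\hH}{\hat{H}}
\newcommand{\tH}{\tilde{H}}
\newcommand{\Hhop}{\hat{H}_{\rm hop}}
\newcommand{\hK}{\hat{K}}
\newcommand{\hM}{\hat{M}}
\newcommand{\hQ}{\hat{Q}}
\newcommand{\hS}{\hat{S}}
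\newcommand{\hV}{\hat{V}}
\newcommand{\hW}{\hat{W}}
\newcommand{\hX}{\hat{X}}
\newcommand{\hY}{\hat{Y}}
\newcommand{\Sx}{\hat{S}^{\rm x}}
\newcommand{\Sy}{\hat{S}^{\rm y}}
\newcommand{\Sz}{\hat{S}^{\rm z}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Gphg}{\Gamma_{\rm phg}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\Large\bf Spectral Gap and Topological Phase Diagram of the Su-Schrieffer-Heeger-Hubbard Chain at Arbitrary Interaction}

\begin{quotation}
\small\noindent
We prove that the half-filled Su-Schrieffer-Heeger-Hubbard chain has a unique ground state and a spectral gap, uniformly in the length, for every value of the interaction $U$ and every nonzero dimerization.
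The hopping amplitudes may be disordered, and the gap is bounded from below by a power of the dimerization.
Tasaki's $\bbZ_2$ index, whose definition presupposes a gap, is therefore defined everywhere off the undimerized line, and we show that it does not depend on $U$.
The topological phase transition thus takes place on this line and nowhere else.
The proof needs no expansion and no numerical input.
It combines an exact identity, which says that dimerization breaks the Yangian symmetry of the Hubbard chain by a multiple of the staggered magnetization, with a sharp three-spin correlation inequality derived from a Lee-Yang theorem.
The inequality holds on any bipartite lattice.
In the same generality we show that the first excited level at half filling contains a spin triplet, and we obtain a criterion for a gap in terms of the spin correlation at a single imaginary time.
\end{quotation}

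\tableofcontents

\section{Introduction}\label{s:intro}
Rigorous index theories for interacting topological insulators take an energy gap as their input.
To turn such a theory into the phase diagram of a concrete model one has to prove that the gap is there, and outside perturbative regimes this is usually the harder problem.

The basic example in one dimension is the Su-Schrieffer-Heeger (SSH) model \cite{SSH} with the Hubbard interaction,
\begin{equation}
\hH_{s,U}=\sum_{j,\sigma}\bigl\{(1-s)\,\hcd_{2j,\sigma}\hc_{2j+1,\sigma}+s\,\hcd_{2j-1,\sigma}\hc_{2j,\sigma}+\text{h.c.}\bigr\}
+U\sum_j(\hn_{j,\up}-\tfrac12)(\hn_{j,\dn}-\tfrac12),
\label{SSHH}
\end{equation}
where $s\in[0,1]$ and $U\in\bbR$.
It is also the standard model of correlated electrons in dimerized polyacetylene \cite{LN}.
Tasaki \cite{Tasaki} constructed a $\bbZ_2$ index for gapped ground states of a class of chains containing \eqref{SSHH}.
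He computed it at $s=0$ and $s=1$, where the chain falls apart into dimers, and found different values.
So there is a phase transition in between.
His argument does not locate the transition, bound the number of transitions, or show that the model is gapped at any given intermediate point.
Field theory and numerical work \cite{CF,Manmana} indicate that the gap closes only at $s=1/2$, whatever the value of $U$.

We prove this conjecture.
For all $U\in\bbR$ and $s\ne1/2$ the gap is at least
\begin{equation}
c\,\Bigl(\frac{|1-2s|}{2+|U|}\Bigr)^8,
\label{introgap}
\end{equation}
with a universal constant $c>0$ (Theorem~\ref{t:gap}), and the index is the sign of $1-2s$ (Corollary~\ref{c:phase}).
Translation invariance is not needed.

\medskip
Let us compare this with what was known.
Stability theorems give a gap when $|U|$ is small compared with $|1-2s|$ \cite{DRS,Hastings}, and cluster expansions give one near $s=0$ and $s=1$ (see, e.g., \cite{KT}).
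Neither reaches weak dimerization at a fixed $U\ne0$, where the model is a perturbation of an interacting critical chain.
The recent computer-assisted proof of the Haldane gap \cite{OpenAI} has been extended to other models \cite{Lu,Grover}, among them the bond-alternating Heisenberg chain at one particular, strong alternation \cite{Lu}.
That method starts from a finite computation at the scale of the correlation length, which diverges in our problem as $s\to1/2$.
The Heisenberg chain, which is the formal limit $U\up\infty$, is special in that it maps to a random-cluster model \cite{AN} whose transition is known to be sharp \cite{DLM}.
The positive association used there has no known counterpart at finite $U$.
Finally, a Lee-Yang theorem for the bipartite Hubbard model was proved by Rayudu, Misawa, Zhao, and Takahashi \cite{RMZT}, and Lee-Yang theorems have been used to obtain a gap in the presence of an external field \cite{RT}; see also \cite{WBGL}.
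Our model has no such field.
To our knowledge, \eqref{introgap} is the first bound on the full spectral gap of the dimerized Hubbard chain that covers all couplings.

\medskip
The idea of the proof is the following.
Uglov and Korepin \cite{UK} found that the infinite uniform Hubbard chain commutes with a nonlocal operator $\hQ$, a generator of a Yangian algebra.
We observe that, with suitable weights in $\hQ$, the dimerized chain formally satisfies
\begin{equation}
[\hH_{s,U},\hQ]=-2(1-2s)\,\hM,\qquad \hM=\sum_j(-1)^j\Sz_j.
\end{equation}
If $\Phi$ is the ground state and $\Psi$ an eigenstate with excitation energy $\Delta$, then
\begin{equation}
\Delta\,|\ex{\Psi|\hQ|\Phi}|=2\,|1-2s|\,|\ex{\Psi|\hM|\Phi}|.
\end{equation}
This bounds the gap from below, provided that $\hM$ connects $\Phi$ to the first excited level and that the matrix element of $\hQ$ is not much larger than that of $\hM$.
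We derive both facts from the Lee-Yang property (Theorems~\ref{t:ineq} and \ref{t:lowest}).
The use of a conservation law that fails in a controlled way off criticality is similar in spirit to the work of Beffara, Duminil-Copin, and Smirnov on parafermionic observables \cite{BDS}.

Section~\ref{s:models} introduces the models and recalls the index.
The results are stated in section~\ref{s:results} and proved in section~\ref{s:proof}.
Section~\ref{s:other} contains an application to other lattices.

\section{The dimerized Hubbard models and their ground states}\label{s:models}

\subsection{General model on a bipartite lattice}\label{s:general}
Let $\Lambda$ be a finite set whose sites carry signs $\eta_j=\pm1$.
Let $t_{i,j}=t_{j,i}$ be real numbers that vanish when $\eta_i=\eta_j$.
On the Fock space of electrons on $\Lambda$ we consider
\begin{equation}
\hH=\Hhop+U\hV,\qquad
\Hhop=\sum_{i,j,\sigma}t_{i,j}\,\hcd_{i,\sigma}\hc_{j,\sigma},\qquad
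\hV=\sum_j(\hn_{j,\up}-\tfrac12)(\hn_{j,\dn}-\tfrac12).
\label{H}
\end{equation}
We identify $\sigma=\up,\dn$ with $\sigma=+1,-1$.
The spin operators are $\Sz_j=(\hn_{j,\up}-\hn_{j,\dn})/2$ and $\hS^+_j=\Sx_j+i\Sy_j=\hcd_{j,\up}\hc_{j,\dn}=(\hS^-_j)^\dagger$.
The Hamiltonian is invariant under spin rotations and under the linear $*$-automorphism $\Gphg(\hc_{j,\sigma})=\eta_j\hcd_{j,\sigma}$.
The unitary transformation
\begin{equation}
\hc_{j,\up}\to\hc_{j,\up},\qquad \hc_{j,\dn}\to\eta_j\,\hcd_{j,\dn}
\label{Shiba}
\end{equation}
leaves $\Hhop$ unchanged and reverses the sign of $U$.

The half-filled sector is the subspace with $|\Lambda|$ electrons.
Several of our statements use the following condition.
\begin{quote}
(S)\quad $U\ge0$, and the restriction of $\hH$ to the half-filled sector has a nondegenerate ground state $\Phi$.
\end{quote}
By Lieb's theorem \cite{Lieb}, (S) holds if $U>0$, the lattice is connected, and the two sublattices have the same size.
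For the chain we shall verify it directly.

Under (S), the state $\Phi$ is a spin singlet and can be taken real in the occupation number basis.
We denote its energy by $E_{\rm GS}$ and the gap above it {\em within the half-filled sector}\/ by $\Delta$.
We write $\ex{\cdot}=\ex{\Phi|\cdot|\Phi}$, $\tH=\hH-E_{\rm GS}$, and, for $\tau\ge0$,
\begin{equation}
\hm_j=\eta_j\Sz_j,\qquad \hM=\sum_j\hm_j,\qquad
G_{i,j}(\tau)=\ex{\hm_i\,e^{-\tau\tH}\,\hm_j}.
\end{equation}
The matrix $G(\tau)$ is real and symmetric, its entries are at most $1/4$ in absolute value, and $\ex{\hm_j}=0$.

\subsection{The dimerized chain}
Let $\Lambda=\bbZ/L\bbZ$ with even $L\ge4$ and $\eta_j=(-1)^j$, and take
\begin{equation}
\Hhop=\sum_jt_j\hK_j,\qquad \hK_j=\sum_\sigma(\hcd_{j,\sigma}\hc_{j+1,\sigma}+\text{h.c.}).
\label{chain}
\end{equation}
We use the same notation on the infinite chain.

\begin{definition}[dimerization]
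Let $\delta\in(0,1]$ and $\ep\in\{1,-1\}$.
The real amplitudes $t_j$ are $(\delta,\ep)$-dimerized if, for all $j$,
\begin{equation}
|t_j|\le1,\qquad \ep\,(-1)^j\,(t_j^2-t_{j-1}^2)\ge\delta.
\label{dim}
\end{equation}
The bond $(j,j+1)$ is called strong if $(-1)^j=\ep$, and weak otherwise.
\end{definition}
Each strong bond is thus required to dominate its two neighbors, and the amplitudes are otherwise arbitrary.
A weak bond may vanish, so open chains that begin and end with a strong bond are included.
The model \eqref{SSHH} with $s\ne1/2$ satisfies \eqref{dim} with $\delta=|1-2s|$ and $\ep=\operatorname{sgn}(1-2s)$.

\subsection{The infinite chain and the index}\label{s:index}
We recall what we need from \cite{Tasaki}.
A state $\omega$ on the infinite chain is a {\em locally-unique gapped ground state}, with gap at least $\gamma>0$, if $\omega(\hA^\dagger[\hH,\hA])\ge0$ for every local operator $\hA$, and
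\begin{equation}
\omega(\hA^\dagger[\hH,\hA])\ge\gamma\,\omega(\hA^\dagger\hA)\quad\text{whenever }\omega(\hA)=0.
\end{equation}
Let $\theta(x)$ rise linearly from $0$ to $2\pi$ over an interval of length $\ell$ and be constant on either side.
The associated twist operator is
\begin{equation}
\hat{U}_\theta=\exp\Bigl[i\sum_j\theta(2j)\,(\hn_{2j,\up}+\hn_{2j+1,\up}-1)\Bigr].
\end{equation}
The following facts are Theorem~2.7, Theorem~3.1, and Corollary~3.3 of \cite{Tasaki}, in the version for electrons given in section~5.1 there.
\begin{itemize}
\item[(T1)] A limit of unique ground states of finite chains, all with gap at least $\gamma$ on the Fock space, is a locally-unique gapped ground state with gap at least $\gamma$.
\item[(T2)] If such a state $\omega$ is $\Gphg$-invariant, then $\omega(\hat{U}_\theta)$ is real and nonzero for all large $\ell$, and its sign does not depend on $\theta$.
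This sign is the index $\Ind_\omega$.
\item[(T3)] The index is constant along a path of such states whose gaps have a common positive lower bound and whose local expectation values are continuous.
\end{itemize}

\section{The gap and the phase diagram}\label{s:results}
We state the results here and postpone the proofs to section~\ref{s:proof}.
Throughout, $c$ and $C$ denote positive numerical constants, which depend on no parameter of the model.

\subsection{Main gap theorem}
\begin{theorem}\label{t:gap}
There is a constant $c>0$ with the following property.
Let $U\in\bbR$, and let the amplitudes on $\bbZ/L\bbZ$ be $(\delta,\ep)$-dimerized.
Assume that some $t_j$ vanishes or that $L\ge4|U|/\delta$.
Then $\hH$ has a unique ground state on the whole Fock space.
This state has $L/2$ electrons of each spin, and the gap above it is at least
\begin{equation}
\gamma(\delta,U)=c\,\Bigl(\frac{\delta}{2+|U|}\Bigr)^8.
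\end{equation}
\end{theorem}
The bound covers spin, charge, and single-electron excitations alike.
It applies to open chains of any length, and to long rings with periodic or antiperiodic boundary conditions.

\subsection{The phase diagram}
\begin{theorem}\label{t:inf}
Let $U\in\bbR$, and let $(t_j)_{j\in\bbZ}$ be $(\delta,\ep)$-dimerized.
The ground states of open chains that begin and end with a strong bond converge, as the chains exhaust $\bbZ$, to a state $\omega$.
The limit is the same if each chain is closed into a ring by a weak bond obeying \eqref{dim}.
The state $\omega$ is a $\Gphg$-invariant locally-unique gapped ground state with gap at least $\gamma(\delta,U)$, and
\begin{equation}
\Ind_\omega=\ep.
\end{equation}
For fixed $\delta$ and $\ep$, its local expectation values are jointly continuous in $U$ and $(t_j)$, the latter with the topology of pointwise convergence.
\end{theorem}
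Specializing to \eqref{SSHH}, we obtain the following.
\begin{corollary}\label{c:phase}
On each of the regions $[0,1/2)\times\bbR$ and $(1/2,1]\times\bbR$ of the $(s,U)$ plane, the SSH-Hubbard chain has a continuous family of $\Gphg$-invariant locally-unique gapped ground states, with gap at least \eqref{introgap}.
The index is $1$ in the first region and $-1$ in the second.
\end{corollary}
By (T3) one cannot pass from one region to the other without a phase transition, and by the corollary there is no transition inside either region.
The phase boundary is therefore exactly the line $s=1/2$.
On this line the gap of the ring is $O(1/L)$ by the Lieb-Schultz-Mattis argument \cite{YOA}, so the assumption of nonzero dimerization cannot be dropped.

\subsection{Correlation inequalities and the lowest excitation}
The next two theorems are the main tools.
They hold for the general model \eqref{H}, in any dimension.
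Let
\begin{equation}
\hY_{i,j}=\frac12\sum_\sigma\sigma\,(\hcd_{i,\sigma}\hc_{j,\sigma}-\hcd_{j,\sigma}\hc_{i,\sigma}),
\end{equation}
which is a multiple of the spin current between $i$ and $j$.

\begin{theorem}\label{t:ineq}
Assume {\em(S)}.
For all sites $i,j,k$, not necessarily distinct, and all $\tau,\tau'\ge0$,
\begin{gather}
G_{i,j}(\tau)\ge0,\label{pos}\\
\bigl|\ex{\hm_k\,e^{-\tau\tH}\,\hY_{i,j}}\bigr|\le G_{k,i}(\tau)+G_{k,j}(\tau)\quad\text{if }\eta_i=-\eta_j,\label{cur}\\
\bigl|\ex{\Sx_i\,e^{-\tau\tH}\,\Sy_j\,e^{-\tau'\tH}\,\Sz_k}\bigr|^2\le2\,G_{i,j}(\tau)\,G_{j,k}(\tau')\,G_{i,k}(\tau+\tau').\label{three}
\end{gather}
\end{theorem}
The sign rule \eqref{pos} is well known at equal times \cite{SQT}; the essential statement is \eqref{three}.
Its constant is optimal, since equality holds for two sites with $U=0$, $\tau=\tau'=0$, and $i=j\ne k$.

\begin{theorem}\label{t:lowest}
Assume {\em(S)}.
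Then $\hM\Phi$ has a nonzero component in the first excited eigenspace of the half-filled sector.
In particular this eigenspace contains a spin triplet.
\end{theorem}

\section{Proofs}\label{s:proof}
Sections~\ref{s:sectors} to \ref{s:lowestproof} deal with the general model \eqref{H}, and the remaining ones with the chain.

\subsection{The sectors away from half filling}\label{s:sectors}
We begin with a known consequence of spin reflection positivity \cite{Lieb,Tian} and include its short proof.
\begin{lemma}\label{l:sectors}
Under {\em(S)}, $\Phi$ is the unique ground state on the whole Fock space, and the gap there is at least $\Delta/2$.
\end{lemma}
\pf
Let $E(p,q)$ be the lowest energy with $p$ up and $q$ down electrons, and put $n=|\Lambda|$.
After the transformation \eqref{Shiba}, the Hamiltonian takes the form $T\otimes1+1\otimes T-U\sum_jD_j\otimes D_j$ on the product of two spinless Fock spaces, where $T$ and $D_j$ are real and conserve the particle number.
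By the Trotter formula, $e^{-\beta\hH}$ is then a limit of sums $\sum_\alpha w_\alpha A_\alpha\otimes A_\alpha$ with $w_\alpha\ge0$ and real, number-conserving $A_\alpha$.
By the Schwarz inequality, the traces $Z_{p,q}$ of $e^{-\beta\hH}$ over the transformed sectors obey $Z_{p,q}^2\le Z_{p,p}Z_{q,q}$.
Letting $\beta\up\infty$ and undoing the transformation gives
\begin{equation}
2E(p,q)\ge E(p,n-p)+E(n-q,q).
\end{equation}
Both sectors on the right are half-filled.
Unless $p=q=n/2$, at least one of them does not contain $\Phi$, and the right-hand side is at least $2E_{\rm GS}+\Delta$.~\qedm

\subsection{The Lee-Yang property}
We need a Lee-Yang theorem in which bilinear operators are inserted at several imaginary times.
It is a variant of the theorem in \cite{RMZT}, and we prove it by Asano's contraction method \cite{Asano,Ruelle}.

Let $\mathfrak{h}$ be the one-particle space, with basis vectors $e_a$, $a=(j,\sigma)$.
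Let $\sJ$ be the diagonal matrix with entries $\sJ_a=\eta_j\sigma$.
The hopping matrix $h$ satisfies $\sJ h\sJ=-h$.
For a matrix $A$ on $\mathfrak{h}$ write $\hq(A)=\sum_{a,b}A_{a,b}\hcd_a\hc_b$, and for $v\in\mathfrak{h}$ define
\begin{equation}
\hX_v=\hq(\sJ vv^\dagger)-\tfrac12\,v^\dagger\sJ v.
\end{equation}
Note that $\hX_v$ is linear in $vv^\dagger$, and that
\begin{equation}
\hX_v^\dagger=\hX_{\sJ v},\qquad \hX_{e_a}=\sJ_a(\hn_a-\tfrac12),\qquad \sum_\sigma\hX_{e_{j,\sigma}}=2\hm_j.
\label{Xfacts}
\end{equation}

\begin{lemma}\label{l:LY}
Let $U\ge0$, let $v_1,\ldots,v_n\in\mathfrak{h}$ be nonzero, and let $\tau_1,\ldots,\tau_n\ge0$.
The polynomial
\begin{equation}
Z(z)=\Tr\bigl[(1-z_1\hX_{v_1})\,e^{-\tau_1\hH}\cdots(1-z_n\hX_{v_n})\,e^{-\tau_n\hH}\bigr]
\end{equation}
satisfies $\overline{Z(z)}=Z(-\bar z)$.
It does not vanish if $0<\re z_k<2/|v_k|^2$ for all $k$.
\end{lemma}
\pf
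Let $\Theta$ be the antilinear $*$-automorphism with $\Theta(\hc_a)=\sJ_a\hcd_a$.
It maps $\hq(A)-\frac12\tr A$ to $-\hq(\sJ A^\dagger\sJ)+\frac12\tr A^\dagger$.
Hence $\Theta(\hX_v)=-\hX_v$ and $\Theta(\hH)=\hH$.
Since $\Tr\Theta(\hA)=\overline{\Tr\hA}$, the first claim follows.

For a matrix $g$ on $\mathfrak{h}$, let $\hat g=\bigoplus_p\bigwedge^pg$ be the induced operator on the Fock space.
The map $g\mapsto\hat g$ is multiplicative, and $\Tr\hat g=\det(1+g)$.
Call $g$ a {\em contraction}\/ if $\sJ-g^\dagger\sJ g$ is positive semidefinite, and a {\em strict}\/ contraction if it is positive definite.
A product of contractions is a contraction, and it is strict if the rightmost factor is.
For a strict contraction $\det(1+g)\ne0$, since $gx=-x$ implies $x^\dagger(\sJ-g^\dagger\sJ g)x=0$.
We use three kinds of contractions.

(i) We have $e^{-\tau\Hhop}=\hat g$ with $g=e^{-\tau h}$, and $g^\dagger\sJ g=\sJ$.

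(ii) Let $0<\re z<2/|v|^2$, and put $\kappa=v^\dagger\sJ v$ and $w=z/(1+z\kappa/2)$.
As $\sJ vv^\dagger$ has rank one, $1-z\hX_v=(1+z\kappa/2)\,\hat g$ with $g=1-w\sJ vv^\dagger$.
This is a contraction because
\begin{equation}
\sJ-g^\dagger\sJ g=(2\re w-\kappa|w|^2)\,vv^\dagger=\frac{2\re z}{|1+z\kappa/2|^2}\,vv^\dagger.
\end{equation}

(iii) Let $\hat\nu_a=\frac12+\sJ_a(\hn_a-\frac12)$, which has eigenvalues $0$ and $1$.
If $0<|\zeta_a|<1$ for all $a$, then $\prod_a\zeta_a^{\hat\nu_a}$ is a nonzero multiple of $\hat g$, where $g=\operatorname{diag}(\zeta_a^{\sJ_a})$ is a strict contraction.

Fix $z$ in the stated domain, and let $Z_m(z)$ be obtained from $Z(z)$ by replacing each $e^{-\tau_k\hH}$ with $(e^{-\tau_k\Hhop/m}e^{-\tau_kU\hV/m})^m$.
In $Z_m$, further replace each interaction factor by $\prod_a\zeta_a^{\hat\nu_a}$, with a new set of variables each time.
This gives a polynomial $p(\zeta)=\sum_\nu p_\nu\zeta^\nu$ of degree at most one in each variable.
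By (i)--(iii), $p(\zeta)\ne0$ if all variables lie in the punctured open unit disk.

Also $p(0)\ne0$.
Indeed $p(0)$ is a nonzero multiple of a product of diagonal matrix elements of operators $\hat g$, with $g$ a contraction, in the state where exactly the modes with $\sJ_a=-1$ are occupied.
Such an element is the determinant of the block of $g$ on the negative eigenspace of $\sJ$.
This block is injective, because $(gx)^\dagger\sJ gx\le-|x|^2$ for $x$ in that eigenspace.
Applying Hurwitz's theorem as any subset of the variables tends to zero, we conclude that $p$ has no zeros in the open unit polydisk.

Since $\sJ_{j,\up}=-\sJ_{j,\dn}$, we have $\hV=-\sum_j(\hat\nu_{j,\up}-\frac12)(\hat\nu_{j,\dn}-\frac12)$.
Consequently $Z_m(z)=\sum_\nu p_\nu r_\nu$, where $r(\zeta)=\sum_\nu r_\nu\zeta^\nu$ is a positive constant times a product of factors
\begin{equation}
1+b\,(\zeta+\zeta')+\zeta\zeta',\qquad b=e^{-\tau_kU/2m}\in(0,1],
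\end{equation}
one for each site and each Trotter step.
These factors have no zeros with $|\zeta|,|\zeta'|<1$, as $|1+b\zeta|^2-|b+\zeta|^2=(1-b^2)(1-|\zeta|^2)$.

Now recall Asano's observation.
If $\alpha_0+\alpha_1\zeta+\alpha_2\zeta'+\alpha_3\zeta\zeta'$ has no zeros in the open bidisk, then $\alpha_0\ne0$, and setting $\zeta=\zeta'$ shows $|\alpha_3|\le|\alpha_0|$.
So $\alpha_0+\alpha_3\zeta$ has no zeros in the open disk.
Applying this to $p(\zeta)r(\zeta')$, one pair of variables at a time, we find that $\sum_\nu p_\nu r_\nu\zeta^\nu$ has no zeros in the open polydisk.
Set all its variables equal to a number in $(0,1)$, let this number tend to $1$, and then let $m\up\infty$.
The limit is $Z(z)$, locally uniformly in $z$.
As $Z(0)>0$, Hurwitz's theorem completes the proof.~\qedm

\medskip
We shall use the lemma only through the following Rayleigh-type inequality, which is familiar from the theory of stable polynomials \cite{Branden}.
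\begin{lemma}\label{l:Ray}
Assume {\em(S)}, and let
\begin{equation}
P(z)=\bigl\langle(1-z_1\hX_{v_1})\,e^{-\tau_1\tH}(1-z_2\hX_{v_2})\cdots e^{-\tau_{n-1}\tH}(1-z_n\hX_{v_n})\bigr\rangle.
\end{equation}
Fix $k\ne l$, give purely imaginary values to the other variables, and write $P=\alpha_0+\alpha_1z_k+\alpha_2z_l+\alpha_3z_kz_l$.
Then $\alpha_0,\alpha_3\in\bbR$, $\alpha_1,\alpha_2\in i\bbR$, and
\begin{equation}
\alpha_0\alpha_3-\alpha_1\alpha_2\ge0.
\label{Ray}
\end{equation}
\end{lemma}
\pf
By Lemma~\ref{l:sectors}, $P$ is the limit of positive multiples of $Z$ as $\tau_n\up\infty$.
So it is enough to prove the claims for $Z$.
The reality properties follow from $\overline{Z(z)}=Z(-\bar z)$.

Suppose that \eqref{Ray} fails.
Then $Z$ vanishes on the graph of the M\"obius map $z_l=-(\alpha_0+\alpha_1z_k)/(\alpha_2+\alpha_3z_k)$.
This map preserves the imaginary axis, and its derivative $(\alpha_0\alpha_3-\alpha_1\alpha_2)/(\alpha_2+\alpha_3z_k)^2$ is positive there, away from the pole.
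Hence $Z$ has a zero at which $\re z_k$ and $\re z_l$ are small and positive.
This zero is simple in $z_l$, so it persists when the other variables are given sufficiently small positive real parts.
That contradicts Lemma~\ref{l:LY}.~\qedm

\subsection{The correlation inequalities}
We prove Theorem~\ref{t:ineq}.
For $n=2$, \eqref{Ray} says that
\begin{equation}
\mathcal{C}_\tau(u,v):=\ex{\hX_u\,e^{-\tau\tH}\hX_v}-\ex{\hX_u}\ex{\hX_v}\ge0\qquad\text{for all }u,v\in\mathfrak{h}.
\label{Cpos}
\end{equation}
Together with \eqref{Xfacts} this gives \eqref{pos}.
If $\eta_i=-\eta_j$, then
\begin{equation}
\sum_\sigma\hX_{e_{i,\sigma}\pm e_{j,\sigma}}=2\,(\hm_i+\hm_j\pm\eta_i\hY_{i,j}).
\end{equation}
Pairing this with $2\hm_k$ in \eqref{Cpos}, for both signs, gives \eqref{cur}.

For $v=e_{j,\up}+e^{i\phi}e_{j,\dn}$, multiplication of Pauli matrices shows that
\begin{equation}
\hX_v=2\eta_j\,\boldsymbol{w}(\phi)\cdot\hat{\boldsymbol{S}}_j,\qquad \boldsymbol{w}(\phi)=(-i\sin\phi,\ i\cos\phi,\ 1).
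\end{equation}
Let $\hX_1,\hX_2,\hX_3$ be operators of this form at the sites $i,j,k$, with $\phi=0,2\pi/3,4\pi/3$.
Their expectation values vanish because $\Phi$ is a singlet.
With the times $\tau$ and $\tau'$, the polynomial of Lemma~\ref{l:Ray} is thus
\begin{equation}
P=1+C_{12}z_1z_2+C_{13}z_1z_3+C_{23}z_2z_3-C_{123}\,z_1z_2z_3,
\end{equation}
where $C_{123}=\ex{\hX_1e^{-\tau\tH}\hX_2e^{-\tau'\tH}\hX_3}$ is purely imaginary.
With $z_3=iy$, \eqref{Ray} reads $C_{12}-iC_{123}\,y+C_{13}C_{23}\,y^2\ge0$.
Since this holds for all real $y$,
\begin{equation}
|C_{123}|^2\le4\,C_{12}C_{13}C_{23}.
\label{disc}
\end{equation}

By rotation invariance, correlations of two spin components are proportional to the Kronecker delta, and those of three are proportional to the Levi-Civita symbol.
The bilinear product of any two of our three vectors $\boldsymbol{w}$ is $3/2$, and their determinant has modulus $3\sqrt3/2$.
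Therefore $C_{12}=6G_{i,j}(\tau)$, $C_{23}=6G_{j,k}(\tau')$, and $C_{13}=6G_{i,k}(\tau+\tau')$, while $|C_{123}|^2$ is $432$ times the left-hand side of \eqref{three}.
Now \eqref{disc} is \eqref{three}.
The same bound holds for any permutation of the three spin components.~\qedm

\subsection{The lowest excitation}\label{s:lowestproof}
We prove Theorem~\ref{t:lowest}.
Let $\Pi$ project onto the eigenspace of $\tH$ with eigenvalue $\Delta$ in the half-filled sector.
The operators $\hX_v$ and the identity span all the $\hq(A)$, and these act irreducibly on that sector.
So there are nonzero vectors $v_1,\ldots,v_n$ with
\begin{equation}
\Psi:=\Pi\,\hX_{v_1}\cdots\hX_{v_n}\Phi\ne0.
\end{equation}
Choose them with $n$ minimal.
Clearly $n\ge1$, and we claim that $n=1$.

Put $\hA(z)=(1-z_1\hX_{v_1})\cdots(1-z_n\hX_{v_n})$.
By minimality, $\Pi\hA(z)\Phi=(-1)^nz_1\cdots z_n\Psi$.
By \eqref{Xfacts}, Lemma~\ref{l:Ray} applies to the following polynomial in the $2n$ variables $z,z'$:
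\begin{equation}
\ex{\hA(\bar z')^\dagger e^{-\tau\tH}\hA(z)}
=\ex{\hA(\bar z')^\dagger}\ex{\hA(z)}+e^{-\Delta\tau}\Bigl(\Vert\Psi\Vert^2\prod_{k=1}^nz_kz_k'+o(1)\Bigr)\qquad(\tau\up\infty).
\end{equation}
Apply it to the pair $(z_1,z_1')$.
The first term on the right factorizes, so by itself it gives zero in \eqref{Ray}.
The next term affects only $\alpha_3$.
Hence
\begin{equation}
\alpha_0\alpha_3-\alpha_1\alpha_2=e^{-\Delta\tau}\Bigl(\alpha_*\Vert\Psi\Vert^2\prod_{k=2}^nz_kz_k'+o(1)\Bigr),
\end{equation}
where $\alpha_*=\lim_{\tau\up\infty}\alpha_0$.
The number $\alpha_*$ is real, and it is close to $1$ when the other variables are small.
If $n\ge2$, we can choose these variables small and imaginary with $\prod_{k\ge2}z_kz_k'<0$, which contradicts \eqref{Ray}.
Thus $n=1$, and with $v=v_1$ we have
\begin{equation}
\mathcal{C}_\tau(\sJ v,v)=\ex{\hX_v^\dagger e^{-\tau\tH}\hX_v}-|\ex{\hX_v}|^2\ge e^{-\Delta\tau}\Vert\Psi\Vert^2.
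\end{equation}

By \eqref{Cpos}, $\mathcal{C}_\tau$ is a positive semidefinite Hermitian form in each of its two arguments.
Such a form is bounded by its trace times the squared norm of the argument.
Using this twice, and then \eqref{Xfacts}, we get
\begin{equation}
\mathcal{C}_\tau(\sJ v,v)\le|v|^4\sum_{a,b}\mathcal{C}_\tau(e_a,e_b)=4|v|^4\,\ex{\hM e^{-\tau\tH}\hM}.
\end{equation}
So $\ex{\hM e^{-\tau\tH}\hM}$ decays no faster than $e^{-\Delta\tau}$, which means that $\Pi\hM\Phi\ne0$.
This vector has total spin one, since $\hM$ is a component of a vector operator and $\Phi$ is a singlet.~\qedm

\subsection{The commutator with the Yangian generator}
From now on we consider the chain \eqref{chain}.
Write $\hY_j=\hY_{j,j+1}$, and for $i\ne j$ let
\begin{equation}
\hW_{i,j}=\hS^+_i\hS^-_j-\hS^-_i\hS^+_j=-2i\,(\Sx_i\Sy_j-\Sy_i\Sx_j)=-\hW_{j,i}.
\end{equation}
For $b\in\bbZ/L\bbZ$, cut the ring at the bond $(b,b+1)$ and order the sites as $b+1,b+2,\ldots,b$.
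Let $\hB_b$ be the sum of $\hW_{i,j}$ over all pairs in which $i$ precedes $j$, and define
\begin{equation}
\hQ_b=\sum_jt_j\hY_j+\frac U2\hB_b.
\end{equation}
For constant $t_j$ this is a finite-volume form of a generator found in \cite{UK}.

\begin{lemma}\label{l:Yang}
For arbitrary real $t_j$ and $U$, and every spin singlet $\Psi$,
\begin{equation}
[\hH,\hQ_b]\Psi=-2\Bigl(\sum_j(t_j^2-t_{j-1}^2)\,\Sz_j+U\,t_b\hY_b\Bigr)\Psi.
\label{Yang}
\end{equation}
\end{lemma}
\pf
Let $A$ be the $L\times L$ matrix whose only nonzero entries are $A_{j,j+1}=t_j$.
Then $[A+A^{\rm T},A-A^{\rm T}]=-2(AA^{\rm T}-A^{\rm T}A)$ is diagonal, with entries $-2(t_j^2-t_{j-1}^2)$.
Therefore
\begin{equation}
\Bigl[\Hhop,\sum_jt_j\hY_j\Bigr]=-2\sum_j(t_j^2-t_{j-1}^2)\,\Sz_j.
\label{Y1}
\end{equation}

Fix $j$, and put $\hp_\sigma=\hcd_{j,\sigma}\hc_{j+1,\sigma}$, $\hat k_\sigma=\hp_\sigma+\hp_\sigma^\dagger$, and $\hat d_\sigma=\hn_{j,\sigma}-\hn_{j+1,\sigma}$.
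One has
\begin{equation}
[\hp_\sigma,\hp_\sigma^\dagger]=\hat d_\sigma,\qquad [\hV,\hp_\sigma]=\hat d_{-\sigma}\hp_\sigma,\qquad \hW_{j,j+1}=\hp_\up^\dagger\hp_\dn-\hp_\up\hp_\dn^\dagger.
\end{equation}
It follows that
\begin{equation}
[\hK_j,\hW_{j,j+1}]=\hat d_\up\hat k_\dn-\hat d_\dn\hat k_\up=-2\,[\hV,\hY_j].
\label{Y2}
\end{equation}
The interaction $\hV$ commutes with all spin operators, and hence with $\hB_b$.
The operator $\hK_j$ commutes with $\hat{\boldsymbol{S}}_j+\hat{\boldsymbol{S}}_{j+1}$ and with the spins at all other sites.
Thus
\begin{equation}
[\hK_j,\hB_b]=[\hK_j,\hW_{j,j+1}]\qquad\text{for }j\ne b.
\label{Y3}
\end{equation}

To treat $j=b$, we move the cut by one step.
With $\hS^\pm_{\rm tot}=\sum_j\hS^\pm_j$,
\begin{equation}
\hB_b-\hB_{b-1}=2\sum_{i\ne b}\hW_{i,b}=2\,(\hS^-_b\hS^+_{\rm tot}-\hS^+_b\hS^-_{\rm tot})+4\Sz_b.
\end{equation}
Both $\Psi$ and $\hK_b\Psi$ are annihilated by $\hS^\pm_{\rm tot}$, and $[\hK_b,\Sz_b]=-\hY_b$.
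Using \eqref{Y3} for $\hB_{b-1}$, we get
\begin{equation}
[\hK_b,\hB_b]\Psi=\bigl([\hK_b,\hW_{b,b+1}]-4\hY_b\bigr)\Psi.
\label{Y4}
\end{equation}
By \eqref{Y2}, \eqref{Y3}, and \eqref{Y4}, the terms proportional to $U$ in $[\hH,\hQ_b]\Psi$ cancel except for $-2Ut_b\hY_b\Psi$.
Adding \eqref{Y1} gives \eqref{Yang}.~\qedm

\subsection{The main gap theorem}\label{s:mainproof}
We need exponential clustering \cite{HK,NS} with an explicit dependence on the gap.
Let $d(i,j)$ be the distance on the ring and $\hA(t)=e^{it\hH}\hA e^{-it\hH}$.
The Lieb-Robinson bound for fermions \cite{NSY} states that, for even operators supported on disjoint sets $I$ and $I'$ at distance $d$,
\begin{equation}
\Vert[\hA(t),\hB]\Vert\le C\,|I|\,|I'|\,\Vert\hA\Vert\,\Vert\hB\Vert\,(e^{v_0|t|}-1)\,e^{-d}.
\label{LR}
\end{equation}
The velocity $v_0$ is a numerical constant, because $|t_j|\le1$ and the on-site term $U\hV$ can be removed by passing to the interaction picture.

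\begin{lemma}\label{l:cluster}
Assume {\em(S)}, $|t_j|\le1$, and $\Delta\le v_0$.
Then $G_{i,j}(0)\le Ce^{-d(i,j)/\xi}$ with $\xi=4v_0/\Delta$.
\end{lemma}
\pf
We follow \cite{HK}, and may assume that $d=d(i,j)\ge\xi$.
Write $G_{i,j}(\tau)=\int e^{-E\tau}d\nu(E)$, where $\nu$ is a real measure on $[\Delta,\infty)$ of total variation at most $1/4$.
Then $\ex{[\hm_i(t),\hm_j]}=-2i\int\sin(Et)\,d\nu(E)$.
Put $T=d/(2v_0)$ and $a=T/(2\Delta)$, so that $a\Delta^2=T^2/(4a)=d/\xi$.
For $E\ge\Delta$,
\begin{equation}
0\le1-\frac2\pi\int_0^\infty\sin(Et)\,e^{-t^2/4a}\,\frac{dt}t=\operatorname{erfc}(E\sqrt a)\le e^{-d/\xi}.
\end{equation}
Integrating against $\nu$ gives
\begin{equation}
G_{i,j}(0)\le\frac14e^{-d/\xi}+\frac1\pi\int_0^\infty\Vert[\hm_i(t),\hm_j]\Vert\,e^{-t^2/4a}\,\frac{dt}t.
\end{equation}
By \eqref{LR} the range $t\le T$ contributes at most $Ce^{-d/2}$.
For $t\ge T$ we bound the commutator by $1/2$ and use $\int_T^\infty e^{-t^2/4a}\,dt/t\le(\xi/2d)\,e^{-d/\xi}$.
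As $\xi\ge4$, the claim follows.~\qedm

\medskip
The heart of the proof is an a priori bound: if the ground state is nondegenerate at all, then the gap is not small.

\begin{lemma}\label{l:apriori}
Assume {\em(S)} and the hypotheses of Theorem~\ref{t:gap}, and put $\mu=(2+U)/\delta$.
Then $\Delta\ge c\,\mu^{-8}$.
\end{lemma}
\pf
After a translation we may take $\ep=1$.
Since $\mu\ge2$, we may also assume that $\Delta\le v_0$.
Define
\begin{equation}
f_k(\tau)=\sum_jG_{k,j}(\tau),\qquad f_*=\max_kf_k(0),\qquad \rho=\max_i\sum_j\sqrt{G_{i,j}(0)}.
\end{equation}

\medskip\noindent
{\em Step 1: the basic inequality.}
If $t_b=0$ for some $b$, let $\hQ=\hQ_b$ and $\hat R=0$.
Otherwise let $\hQ=L^{-1}\sum_b\hQ_b$ and $\hat R=(U/L)\sum_bt_b\hY_b$.
In both cases Lemma~\ref{l:Yang} and \eqref{dim} give
\begin{equation}
-\tH\hQ\Phi=2\Bigl(\sum_j\delta_j\hm_j+\hat R\Bigr)\Phi\qquad\text{with all }\delta_j\ge\delta.
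\end{equation}
By \eqref{cur}, and because $L\ge4U/\delta$ in the second case, $|\ex{\hm_ke^{-u\tH}\hat R}|\le(\delta/2)f_k(u)$ for all $u\ge0$.
As $\hm_k\Phi$ is orthogonal to $\Phi$, the positivity \eqref{pos} yields
\begin{equation}
-\ex{\hm_ke^{-\tau\tH}\hQ}=-\int_\tau^\infty\ex{\hm_ke^{-u\tH}\tH\hQ}\,du\ge\delta\int_\tau^\infty f_k(u)\,du.
\end{equation}
Now $\hQ=\sum_jt_j\hY_j+\frac U4\sum_{i\ne j}\beta_{i,j}\hW_{i,j}$, where the sum is over ordered pairs and $|\beta_{i,j}|\le1$.
Using \eqref{cur} again, we arrive at
\begin{equation}
\delta\int_\tau^\infty f_k(u)\,du\le2f_k(\tau)+\frac U4\sum_{i\ne j}\bigl|\ex{\hm_ke^{-\tau\tH}\hW_{i,j}}\bigr|.
\label{basic}
\end{equation}

\medskip\noindent
{\em Step 2: long times.}
The three-spin inequality \eqref{three} gives
\begin{equation}
\bigl|\ex{\hm_ke^{-\tau\tH}\hW_{i,j}}\bigr|\le4\sqrt{2\,G_{k,i}(\tau)\,G_{i,j}(0)\,G_{k,j}(\tau)}\le2\sqrt{2\,G_{i,j}(0)}\,\bigl(G_{k,i}(\tau)+G_{k,j}(\tau)\bigr).
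\end{equation}
So the right-hand side of \eqref{basic} is at most $(2+\sqrt2\,U\rho)f_k(\tau)$.
Sum over $k$, and note that $F(\tau)=\sum_kf_k(\tau)$ equals $\ex{\hM e^{-\tau\tH}\hM}$.
By Theorem~\ref{t:lowest}, $F$ is a finite sum of decaying exponentials with positive coefficients whose smallest rate is exactly $\Delta$.
Hence $F(\tau)^{-1}\int_\tau^\infty F(u)\,du\to1/\Delta$ as $\tau\up\infty$, and
\begin{equation}
\frac1\Delta\le\frac{2+\sqrt2\,U\rho}{\delta}\le\sqrt2\,\mu\,\max\{1,\rho\}.
\label{long}
\end{equation}
Lemma~\ref{l:cluster} alone gives only $\rho\le C/\Delta$, which is not enough.
We need to gain a power of $\Delta$.

\medskip\noindent
{\em Step 3: time zero.}
The matrix of $\hW_{i,j}$ is real and antisymmetric, that of $\hm_k$ is real and symmetric, and $\Phi$ is real.
Therefore $\ex{\hm_k\hW_{i,j}}=\frac12\ex{[\hm_k,\hW_{i,j}]}$.
This vanishes unless $k\in\{i,j\}$, and then its modulus is $|\ex{\Sx_i\Sx_j+\Sy_i\Sy_j}|=2G_{i,j}(0)$.
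Thus \eqref{basic} at $\tau=0$ gives
\begin{equation}
\int_0^\infty f_k(u)\,du\le\mu\,f_k(0)\le\mu f_*.
\label{susc}
\end{equation}

\medskip\noindent
{\em Step 4: a bound on $\rho$.}
By Lemma~\ref{l:cluster} there is a positive integer $R\le C\xi\log\xi$ such that
\begin{equation}
\sum_{j:\,d(j,k)>R}\sqrt{G_{k,j}(0)}\le1\qquad\text{for all }k.
\label{tail}
\end{equation}
Put $n=2R+1$.
Fix $k$, and let $I=\{j:d(j,k)\le R\}$ and $\hM_I=\sum_{j\in I}\hm_j$.
By \eqref{pos} and \eqref{susc},
\begin{equation}
\ex{\hM_I\tH^{-1}\hM_I}=\sum_{i,j\in I}\int_0^\infty G_{i,j}(u)\,du\le n\mu f_*.
\end{equation}
The operator $\hM_I$ commutes with $\hV$ and with all but at most $n+1$ of the $\hK_j$.
A single hop changes it by at most $1$, and $\Vert[\hM_I,[\hK_j,\hM_I]]\Vert\le2$.
Therefore
\begin{equation}
\ex{\hM_I\tH\hM_I}=\tfrac12\ex{[\hM_I,[\hH,\hM_I]]}\le2n.
\end{equation}
The Schwarz inequality now gives $\Vert\hM_I\Phi\Vert^4\le2n^2\mu f_*$.
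On the other hand, \eqref{tail} implies $f_k(0)\le1+\ex{\hm_k\hM_I}\le1+\frac12\Vert\hM_I\Phi\Vert$.
Taking the maximum over $k$, we find
\begin{equation}
f_*\le1+\tfrac12(2n^2\mu f_*)^{1/4},\qquad\text{and hence}\qquad f_*\le C\,n^{2/3}\mu^{1/3}.
\end{equation}
By \eqref{tail} and the Schwarz inequality once more,
\begin{equation}
\rho\le1+\sqrt{nf_*}\le C\,n^{5/6}\mu^{1/6}.
\label{rho}
\end{equation}

\medskip\noindent
{\em Step 5: conclusion.}
We have $n\le C\xi\log\xi\le C\xi^{41/40}$.
Inserting \eqref{rho} into \eqref{long} gives $\xi\le C\mu^{7/6}\xi^{41/48}$.
This means that $\xi\le C\mu^8$, which is the claim.~\qedm

\medskip
We can now prove Theorem~\ref{t:gap}.
By the transformation \eqref{Shiba} we may assume that $U\ge0$.
Multiply all weak bonds by $\lambda\in[0,1]$.
The hypotheses of the theorem then hold for every $\lambda$, with the same $\delta$.

At $\lambda=0$ the chain consists of independent dimers.
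The eigenvalues of a dimer with amplitude $t\ne0$ are $\pm t$, $\pm U/2$, and $\pm\sqrt{U^2/4+4t^2}$.
The lowest one is simple and belongs to a state with two electrons.
So (S) holds at $\lambda=0$.

The set of $\lambda$ for which (S) holds is open in $[0,1]$, by continuity of the eigenvalues.
It is also closed, since on this set the gap is bounded from below by Lemma~\ref{l:apriori}.
Hence (S) holds at $\lambda=1$.
Lemmas~\ref{l:apriori} and \ref{l:sectors} finish the proof.~\qedm

\subsection{The infinite chain}
It remains to prove Theorem~\ref{t:inf}.
Finite-volume ground states have a definite particle number, so it suffices to consider an even local operator $\hA$.
Let $I\subset I'$ be intervals that begin and end with strong bonds, and suppose that the support of $\hA$ lies in $I$ at distance $d$ from its ends.
The system on $I'$ may be an open chain or a sufficiently long ring.
Multiply the weak bonds that join $I$ to the rest, of which there are at most two, by $\lambda\in[0,1]$.
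By Theorem~\ref{t:gap} the gap is at least $\gamma=\gamma(\delta,U)$ for all $\lambda$.

For a differentiable path of Hamiltonians with a nondegenerate ground state and a gap at least $\gamma$, the spectral flow formula \cite{BMNS} states that
\begin{equation}
\frac d{d\lambda}\ex{\hA}_\lambda=i\int_{\bbR}w(t)\,\bigl\langle[(\partial_\lambda\hH)(t),\hA]\bigr\rangle_\lambda\,dt,
\end{equation}
where $w$ is an integrable function that depends only on $\gamma$.
At $\lambda=0$ the expectation value is that in the open chain $I$.
By \eqref{LR}, the ground state expectation values of $\hA$ in $I$ and in $I'$ therefore differ by at most
\begin{equation}
C_{\hA}\int_{\bbR}|w(t)|\,\min\{1,e^{v_0|t|-d}\}\,dt,
\end{equation}
where $C_{\hA}$ depends only on $\hA$.
This tends to zero as $d\up\infty$.
So the limit $\omega$ exists and is the same for open chains and rings.
The convergence is uniform over all $(\delta,\ep)$-dimerized amplitudes and bounded $U$, which gives the stated continuity.
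Each finite-volume ground state is unique and hence $\Gphg$-invariant, and $\omega$ inherits this invariance.
It is a locally-unique gapped ground state by (T1).

To find the index, scale all weak bonds to zero.
By what we have just shown and by (T3), the index does not change.
The final state is a product over the strong bonds.
Each dimer contains exactly one up electron, which by $\Gphg$-invariance sits on either site with probability $1/2$.
As in \cite{Tasaki}, this gives $\omega(\hat{U}_\theta)=1$ if $\ep=1$.
If $\ep=-1$ it gives
\begin{equation}
\omega(\hat{U}_\theta)=-\prod_j\cos\frac{\theta(2j)-\theta(2j-2)}2,
\end{equation}
which is negative for large $\ell$.
Thus $\Ind_\omega=\ep$.~\qedm

\section{Other models}\label{s:other}
Only Lemma~\ref{l:Yang} is essentially one-dimensional.
On a general bipartite lattice, Theorems~\ref{t:ineq} and \ref{t:lowest} reduce the question of a gap to an estimate of the spin correlation at one imaginary time.
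The argument is modeled on the derivation of Simon-Lieb inequalities from Ward identities in \cite{AS}.

\begin{theorem}\label{t:SL}
Consider the general model \eqref{H} under {\em(S)}, and put $g_{i,j}(\tau)=\sqrt{2G_{i,j}(\tau)}$.
Then
\begin{equation}
g_{i,j}(\tau+\tau')\le\sum_kg_{i,k}(\tau)\,g_{k,j}(\tau').
\label{SL}
\end{equation}
If $q:=\max_i\sum_jg_{i,j}(\tau)<1$ for some $\tau>0$, then the gap on the whole Fock space is at least $\tau^{-1}\log(1/q)$.
\end{theorem}
\pf
The operator $\sum_k\Sz_k$ commutes with $\hH$ and annihilates $\Phi$, and its commutator with $\Sy_j$ is $-i\Sx_j$.
Hence
\begin{equation}
G_{i,j}(\tau+\tau')=\Bigl|\sum_k\ex{\Sx_i\,e^{-\tau\tH}\,\Sz_k\,e^{-\tau'\tH}\,\Sy_j}\Bigr|.
\end{equation}
Bounding each term by \eqref{three} gives \eqref{SL}.
Iteration yields $g_{i,j}(n\tau)\le q^n$, and so $\ex{\hM e^{-n\tau\tH}\hM}\le|\Lambda|^2q^{2n}$.
Letting $n\up\infty$ and using Theorem~\ref{t:lowest}, we get $\Delta\ge(2/\tau)\log(1/q)$.
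Lemma~\ref{l:sectors} completes the proof.~\qedm

\medskip
The criterion needs neither translation invariance nor a spatial reflection symmetry.

\section{Discussion}
We have shown that the half-filled SSH-Hubbard chain is gapped whenever it is dimerized, however strong the interaction and however weak the dimerization.
Together with the index theory of \cite{Tasaki}, this determines its topological phase diagram.
The dimerized chain is not solved at any stage.
Integrability enters only through one conserved quantity of the uniform chain, whose failure to be conserved has a definite sign with respect to the Lee-Yang structure.

The exponent $8$ is certainly not optimal.
For $U\ne0$ the gap is expected to vanish like $\delta^{2/3}$, up to logarithmic corrections \cite{CF}.
Our estimate \eqref{long} discards all cancellations in the nonlocal part of $\hQ$, and a sharp result would have to exploit them.

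We should also say what is not proved.
The state of Theorem~\ref{t:inf} is locally unique and is the common limit of open chains and rings, which is what the index theory requires.
We have not shown that it is the only ground state of the infinite chain.
The interaction must be the same at every site, since the cancellation in Lemma~\ref{l:Yang} depends on this.
Finally, the extended Hubbard model with Hund's coupling discussed in \cite{Tasaki}, which interpolates between a dimer state and the Haldane chain, is outside the scope of Theorem~\ref{t:gap}.
We know of no analogue of Lemma~\ref{l:Yang} that produces its N\'eel order parameter, and we leave open whether it is gapped for all values of Hund's coupling.

\begin{thebibliography}{99}

\bibitem{SSH}
W.P. Su, J.R. Schrieffer, and A.J. Heeger, {\em Solitons in polyacetylene}\/, Phys. Rev. Lett. {\bf 42}, 1698 (1979).

\bibitem{LN}
E.H. Lieb and B. Nachtergaele, {\em Stability of the Peierls instability for ring-shaped molecules}\/, Phys. Rev. B {\bf 51}, 4777 (1995).

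\bibitem{Tasaki}
H. Tasaki, {\em Rigorous index theory for one-dimensional interacting topological insulators}\/, arXiv:2111.07335.

\bibitem{CF}
M.C. Cross and D.S. Fisher, {\em A new theory of the spin-Peierls transition with special relevance to the experiments on TTFCuBDT}\/, Phys. Rev. B {\bf 19}, 402 (1979).

\bibitem{Manmana}
S.R. Manmana, A.M. Essin, R.M. Noack, and V. Gurarie, {\em Topological invariants and interacting one-dimensional fermionic systems}\/, Phys. Rev. B {\bf 86}, 205119 (2012).

\bibitem{DRS}
W. De Roeck and M. Salmhofer, {\em Persistence of exponential decay and spectral gaps for interacting fermions}\/, Commun. Math. Phys. {\bf 365}, 773 (2019).

\bibitem{Hastings}
M.B. Hastings, {\em The stability of free Fermi Hamiltonians}\/, J. Math. Phys. {\bf 60}, 042201 (2019).

\bibitem{KT}
T. Kennedy and H. Tasaki, {\em Hidden symmetry breaking and the Haldane phase in $S=1$ quantum spin chains}\/, Commun. Math. Phys. {\bf 147}, 431 (1992).

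\bibitem{OpenAI}
OpenAI, {\em The periodic spin-one Haldane gap}\/, preprint (2026), github.com/openai/math.

\bibitem{Lu}
S. Lu, {\em Bridging gaps with tensor networks: From the Haldane gap and beyond}\/, arXiv:2611.11049.

\bibitem{Grover}
T. Grover, {\em Extensions of the Haldane gap proof: higher dimensions, near degeneracy, fermions and tensor-network states}\/, arXiv:2611.07400.

\bibitem{AN}
M. Aizenman and B. Nachtergaele, {\em Geometric aspects of quantum spin states}\/, Commun. Math. Phys. {\bf 164}, 17 (1994).

\bibitem{DLM}
H. Duminil-Copin, J.-H. Li, and I. Manolescu, {\em Universality for the random-cluster model on isoradial graphs}\/, Electron. J. Probab. {\bf 23}, no.~96 (2018).

\bibitem{RMZT}
C. Rayudu, T. Misawa, A. Zhao, and J. Takahashi, {\em Lee-Yang theorem for fermions}\/, arXiv:2609.23942.

\bibitem{RT}
C. Rayudu and J. Takahashi, {\em Spectral gap of Lee-Yang Hamiltonians}\/, arXiv:2607.10765.

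\bibitem{WBGL}
B. Wong, S. Bravyi, D. Gosset, and Y. Liu, {\em Lee-Yang tensors and Hamiltonian complexity}\/, arXiv:2602.03605.

\bibitem{UK}
D.B. Uglov and V.E. Korepin, {\em The Yangian symmetry of the Hubbard model}\/, Phys. Lett. A {\bf 190}, 238 (1994); arXiv:hep-th/9310158.

\bibitem{BDS}
V. Beffara, H. Duminil-Copin, and S. Smirnov, {\em On the critical parameters of the $q\ge4$ random-cluster model on isoradial graphs}\/, J. Phys. A {\bf 48}, 484003 (2015).

\bibitem{Lieb}
E.H. Lieb, {\em Two theorems on the Hubbard model}\/, Phys. Rev. Lett. {\bf 62}, 1201 (1989).

\bibitem{YOA}
M. Yamanaka, M. Oshikawa, and I. Affleck, {\em Nonperturbative approach to Luttinger's theorem in one dimension}\/, Phys. Rev. Lett. {\bf 79}, 1110 (1997).

\bibitem{SQT}
S.-Q. Shen, Z.-M. Qiu, and G.-S. Tian, {\em Ferrimagnetic long-range order of the Hubbard model}\/, Phys. Rev. Lett. {\bf 72}, 1280 (1994).

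\bibitem{Tian}
G.-S. Tian, {\em Charge and spin excitation gaps in half-filled strongly correlated electron systems: A rigorous result}\/, Phys. Rev. B {\bf 58}, 7612 (1998).

\bibitem{Asano}
T. Asano, {\em Theorems on the partition functions of the Heisenberg ferromagnets}\/, J. Phys. Soc. Jpn. {\bf 29}, 350 (1970).

\bibitem{Ruelle}
D. Ruelle, {\em Extension of the Lee-Yang circle theorem}\/, Phys. Rev. Lett. {\bf 26}, 303 (1971).

\bibitem{Branden}
P. Br\"and\'en, {\em Polynomials with the half-plane property and matroid theory}\/, Adv. Math. {\bf 216}, 302 (2007).

\bibitem{HK}
M.B. Hastings and T. Koma, {\em Spectral gap and exponential decay of correlations}\/, Commun. Math. Phys. {\bf 265}, 781 (2006).

\bibitem{NS}
B. Nachtergaele and R. Sims, {\em Lieb-Robinson bounds and the exponential clustering theorem}\/, Commun. Math. Phys. {\bf 265}, 119 (2006).

\bibitem{NSY}
B. Nachtergaele, R. Sims, and A. Young, {\em Lieb-Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems}\/, Contemp. Math. {\bf 717}, 93 (2018).

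\bibitem{BMNS}
S. Bachmann, S. Michalakis, B. Nachtergaele, and R. Sims, {\em Automorphic equivalence within gapped phases of quantum lattice systems}\/, Commun. Math. Phys. {\bf 309}, 835 (2012).

\bibitem{AS}
M. Aizenman and B. Simon, {\em Local Ward identities and the decay of correlations in ferromagnets}\/, Commun. Math. Phys. {\bf 77}, 137 (1980).

\end{thebibliography}
\end{document}
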